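\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Id{\mathrm{Id}}
\def\G{\mathcal{G}}

\begin{document}

\title[A KMT theorem for rough paths and the It\^o-map]
{A Koml\'os--Major--Tusn\'ady theorem for H\"older rough paths and for the It\^o-map}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Random walks converge to Brownian motion as H\"older rough paths, and so the difference equations they drive converge to diffusions. We determine the speed of this convergence. For independent, identically distributed increments in $\R^d$ with an exponential moment, we construct a coupling under which the $\alpha$-H\"older rough path distance is $O(n^{\alpha-1/2}\log n)$. Under the same coupling, the solution of any equation with $C^3_b$ coefficients stays within $O(n^{-1/2}\log n)$ of the limiting diffusion. No ellipticity, bracket or commutativity condition is imposed. The second rate is optimal, logarithm included, for every non-Gaussian law. Thus the Koml\'os--Major--Tusn\'ady theorem extends to stochastic differential equations without loss.
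\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background in Rough Path theory}

Lyons' theory \cite{L} solves
\begin{equation}\label{SDE}
dX=\sigma(X)\,dB+b(X)\,dt
\end{equation}
in two steps. One first enhances $B$ by its iterated integrals, and then applies a continuous map, the It\^o-map. Friz \cite{F} showed that a H\"older metric can be used here, and that the It\^o-map is locally Lipschitz for it. He proved that several polygonal approximations converge in this metric, and deduced the Support Theorem in H\"older norm. Those polygons are made from the Brownian path itself, and their rates of convergence are now well understood \cite{FR}.

Discrete models, and simulations based on coin tossing, are driven by random walks instead. These also converge as H\"older rough paths \cite{BFH}, but only in law. To measure the error one has to choose a coupling, and the question is how good a coupling can be.

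For the driving path the answer is classical. By the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}, extended to $\R^d$ by Einmahl \cite{Ei} and Zaitsev \cite{Za}, a walk with exponential moments can be kept within $O(\log n)$ of a Brownian motion for $n$ steps. After scaling this is $n^{-1/2}\log n$. The result does not pass to (\ref{SDE}), for two reasons. The It\^o-map is discontinuous in the uniform norm unless the vector fields commute. Also, these couplings look into the future, so the two solutions cannot be compared by It\^o calculus in a common filtration.

Weaker rates are known. Skorokhod embedding gives every order below $1/4$ for scalar diffusions \cite{AKU}. Stein's method gives rates for enhanced walks tested against smooth functionals \cite{CD}. Friz and Kifer \cite{FK} obtain a rate $n^{-\delta}$, with a small $\delta>0$, for a large class of dependent sequences. For schemes with \emph{Gaussian} increments, couplings were used to improve on the strong order in \cite{AJK}, \cite{Da}, \cite{FL}. For general increments and non-commuting vector fields we know of no earlier result reaching the exponent $1/2$, even with a loss of $n^{\epsilon}$.

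\subsection{Definitions and outline}

Throughout, $\xi,\xi_0,\xi_1,\dots$ are i.i.d.\ in $\R^d$ with
$$
E\xi=0,\qquad E\,\xi\otimes\xi=\Id,\qquad Ee^{2\lambda_0|\xi|}<\infty\ \text{ for some }\lambda_0>0 .
$$
Let $S_k=\sum_{a<k}\xi_a$, interpolated linearly. For a standard Brownian motion $B$ in $\R^d$, set
$$
S^n_t=n^{-1/2}S_{nt},\qquad B^n_t=n^{-1/2}B_{nt},\qquad 0\le t\le1 .
$$
Bold letters denote the enhanced paths, with Stratonovich integrals in the Brownian case. For $\alpha\in(1/3,1/2)$ the metric of \cite{F} is
$$
\rho(\mathbf X,\mathbf Y)=\max_{k=1,2}\ \sup_{0\le s<t\le1}\frac{|X^k_{s,t}-Y^k_{s,t}|}{|t-s|^{k\alpha}},
$$
where $X^1,X^2$ are the increments and the second iterated integrals.

Let $\sigma:\R^D\to L(\R^d,\R^D)$ and $b:\R^D\to\R^D$ be in $C^3_b$, that is, bounded together with three continuous derivatives. Let $X$ solve the It\^o equation (\ref{SDE}) driven by $B^n$. Let $X^n$ have the same starting point, be linear between multiples of $1/n$, and satisfy
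\begin{equation}\label{Euler}
X^n_{(k+1)/n}=X^n_{k/n}+n^{-1/2}\sigma(X^n_{k/n})\,\xi_k+n^{-1}b(X^n_{k/n}).
\end{equation}
We write $\|\cdot\|_q$ for the $L^q$ norm. Constants $c,C$ may depend on the law of $\xi$, on $q$, $\alpha$, the dimensions and the $C^3_b$ norms. They never depend on $n$.

\begin{theorem}\label{main}
For every $n\ge2$ there is a coupling of $S$ and $B$ such that, for all $q<\infty$, all $\alpha\in(1/3,1/2)$, all $\sigma,b\in C^3_b$ and every starting point,
\begin{align}
\big\|\rho(\mathbf S^n,\mathbf B^n)\big\|_q&\le C\,n^{\alpha-1/2}\log n,\label{rate1}\\
\Big\|\sup_{0\le t\le1}|X^n_t-X_t|\Big\|_q&\le C\,\frac{\log n}{\sqrt n}.\label{rate2}
\end{align}
\end{theorem}

The idea is to pass from $S$ to $B$ one dyadic scale at a time. At each scale we change the midpoint of every block and keep its endpoints. Different blocks are changed independently, and the change preserves first and second moments. The errors therefore add up like a martingale, although the coupling as a whole is not adapted. A typical scale costs $n^{-1/2}$, and there are about $\log n$ scales.

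In {\bf Section \ref{sec2}} we construct a coupling with this structure by shuffling the increments. {\bf Section \ref{sec3}} proves (\ref{rate1}). Combined with the Lipschitz estimate of \cite{F}, this would give only exponents $1/2-\alpha<1/6$ for the solutions. We therefore study the It\^o-map on a single block in {\bf Section \ref{sec4}}, and prove (\ref{rate2}) in {\bf Section \ref{sec5}}. {\bf Section \ref{sec6}} contains applications and the lower bounds.

{\bf Remarks:}
-Coupling the midpoints of dyadic blocks is the method of \cite{KMT}; see \cite{Ch} for an inductive version. Davie \cite{Da} brought it to stochastic differential equations in order to treat L\'evy areas.

-Theorem \ref{coupling}(c) below is the known estimate of \cite{KMT}, \cite{Za}, in moment form. We have to prove it for our own coupling, because we also need properties (a) and (b).

-The transport argument in the appendix follows \cite{OV}, \cite{LNP}, \cite{Bo}, \cite{FKo}. The passage from local to global errors in Lemma \ref{global} is Milstein's \cite{MT}.

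-Dependent increments, as in \cite{FK}, are not treated here.

\section{A dyadic coupling by shuffling}\label{sec2}

Put $N=\lceil\log_2n\rceil$ and $J=2N$. A \emph{block of level $j$} is a set of integers $I=[l2^j,(l+1)2^j)\subset[0,2^J)$. For $j\ge1$, let $I^-,I^+$ be its left and right halves, and define
$$
\chi_I=1_{I^-}-1_{I^+},\qquad \Lambda_I(k)=|I|^{-1}\sum_{a<k}\chi_I(a),
$$
$$
\xi(I)=\sum_{a\in I}\xi_a,\qquad D_I=\sum_a\chi_I(a)\xi_a .
$$
We interpolate $\Lambda_I$ linearly. It is a tent function of height $1/2$. Haar expansion gives
$$
S_t=t2^{-J}S_{2^J}+\sum_ID_I\Lambda_I(t).
$$
Similarly, if $\Gamma\sim N(0,2^J\Id)$ and $Z_I\sim N(0,|I|\,\Id)$ are all independent, then
\begin{equation}\label{Bbar}
\bar B_t=t2^{-J}\Gamma+\sum_IZ_I\Lambda_I(t)
\end{equation}
is a standard Gaussian walk. We add independent Brownian bridges on the unit intervals to obtain $B$. Set
$$
e_I=D_I-Z_I,\qquad \kappa_j(q)=\|e_I\|_q\quad(I\text{ of level }j).
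$$

\begin{theorem}\label{coupling}
The variables $\Gamma,Z_I$ can be constructed so that the following hold for all $q<\infty$.

{\rm(a)} The triples $(\xi(I),D_I,Z_I)$ of a given level are i.i.d., and $Z_I$ is independent of $\xi(I)$. For each $j$, the family of all $Z_I$ of level less than $j$ is independent of the family formed by $\Gamma$ and all triples of level at least $j$.

{\rm(b)} $\sum_{j=1}^J\kappa_j(q)\le CN$.

{\rm(c)} $\big\|\max_{k\le2^N}|S_k-B_k|\big\|_q\le CN$.
\end{theorem}

We need one estimate on sums with random signs. Its proof is in the appendix.

\begin{lemma}\label{signs}
Let $m\le M$ and $v_1,\dots,v_m\in\R^d$, and let $\varepsilon_i$ be independent fair signs. Put
$$
Y=\sum_i\varepsilon_iv_i,\qquad A=\sum_iv_i\otimes v_i,\qquad Q=|A-M\,\Id|^2/M .
$$
There is a coupling of $Y$ with $Z\sim N(0,M\,\Id)$, depending measurably on $(v_i)$, with the following property. If $\sum_i|v_i|^6\le RM$, then
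$$
\|Y-Z\|_p\le C(d,R)\,(p+Q)\qquad\text{for all }p\ge1 .
$$
\end{lemma}

{\bf Proof of Theorem \ref{coupling}.}

\emph{Step 1: the construction.} Let $\xi^{(0)}=(\xi_a)_{a<2^J}$. We obtain $\xi^{(j)}$ from $\xi^{(j-1)}$ as follows. For each block $I$ of level $j$ and each $a\in I^-$, toss a new fair sign $\varepsilon^j_a$. Exchange the entries at $a$ and $a^*=a+2^{j-1}$ if the sign is $-1$. Attach also an independent uniform variable $\vartheta_I$ to each block.

Given all the signs, $\xi^{(j)}$ is a rearrangement of $\xi^{(0)}$ within the blocks of level $j$. Hence $\xi^{(j)}$ is i.i.d.\ and independent of all signs and uniform variables. Let $\G_j$ be generated by $\xi^{(j)}$ and by the signs and uniform variables of level greater than $j$. Then $\G_{j-1}$ is generated by $\G_j$ and the signs and uniform variables of level $j$, and the latter are independent of $\G_j$.

Define a truncation at level $j$ by
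$$
K_j=(2^j/N)^{1/6},\qquad \zeta_j(x)=x1_{|x|\le K_j}-E[\xi1_{|\xi|\le K_j}].
$$
For $I$ of level $j$ put
$$
v_a=\zeta_j(\xi^{(j)}_a)-\zeta_j(\xi^{(j)}_{a^*})\quad(a\in I^-),\qquad Y_I=\sum_{a\in I^-}\varepsilon_a^jv_a .
$$
Shuffles of lower level do not move entries between the halves of $I$. Therefore $Y_I=\sum_a\chi_I(a)\zeta_j(\xi_a)$, and
\begin{equation}\label{split}
D_I=Y_I+H_I,\qquad H_I=\sum_a\chi_I(a)\,\xi_a1_{|\xi_a|>K_j}.
\end{equation}

The $v_a$ are $\G_j$-measurable. Apply Lemma \ref{signs} to them with $M=2^j$, and write $A_I,Q_I$ for the quantities appearing there. Use $\vartheta_I$ to sample $Z_I$ from its conditional law given $Y_I$ in that coupling. Take $\Gamma$ independent of everything else.

Given $\G_j$, the $Z_I$ of level $j$ are independent with law $N(0,2^j\Id)$. They are $\G_{j-1}$-measurable. By induction, all $Z_I$ of level at most $j$ are independent of each other and of $\G_j$. The triple of $I$ is a fixed function of the restriction of $\xi^{(j)}$ to $I$, of the level $j$ signs in $I$, and of $\vartheta_I$. Moreover $\xi(I)$ is $\G_j$-measurable. This proves (a).

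\emph{Step 2: proof of (b).} Let $C_j$ be the covariance of $\zeta_j(\xi)$. Then $EA_I=2^jC_j$, and
\begin{equation}\label{bias}
|C_j-\Id|\le Ce^{-cK_j},\qquad \sum_{j\ge1}2^je^{-cK_j}\le CN .
\end{equation}
Call a block $I$ of level $j$ \emph{good} if $\sum_{a\in I}|\zeta_j(\xi_a)|^6\le R2^j$. This event belongs to $\G_j$, and on it $\sum|v_a|^6\le32R2^j$. The summands are at most $64\cdot2^j/N$ and have bounded mean. Apply the exponential Markov inequality with parameter $N/(64\cdot2^j)$, using $e^y\le1+2y$ on $[0,1]$. This gives
\begin{equation}\label{bad}
P(I\text{ is not good})\le e^{-N(R-C)/64}.
\end{equation}

The usual moment bound for sums of independent centred variables gives, for $q\ge2$,
$$
\|H_I\|_q\le C2^{j/2}e^{-cK_j},\qquad \|Q_I\|_q\le C+C2^je^{-cK_j},\qquad\|Y_I-Z_I\|_{2q}\le C2^{j/2}.
$$
Use Lemma \ref{signs} when $I$ is good. When it is not, use Cauchy--Schwarz and (\ref{bad}), with $R$ large in terms of $q$. We get $\kappa_j(q)\le C+C2^je^{-cK_j}$, and (b) follows from (\ref{bias}).

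For the rest of the proof fix $k\le2^N$ and a large number $L$. Let $I_j$ be the block of level $j$ containing $k$. These are the only blocks for which $\Lambda_I(k)$ can be non-zero. Let $\mathcal A$ be the event that $I_1,\dots,I_J$ are all good, and choose $R$ so that $P(\mathcal A^c)\le e^{-LN}$. Constants may now depend on $L$.

\emph{Step 3: the large increments.} Let $j(a)$ be the largest $j\le J$ with $K_j<|\xi_a|$, or $0$ if there is none. By (\ref{split}),
$$
\sum_IH_I\Lambda_I(k)=\sum_ac_a\xi_a,\qquad c_a=\sum_{I\text{ of level}\,\le j(a)}\chi_I(a)\Lambda_I(k).
$$
Now $c_a$ is a partial Haar expansion of $1_{[0,k)}$. It equals $1_{[0,k)}(a)$ minus the average of $1_{[0,k)}$ over the block of level $j(a)$ containing $a$. So $|c_a|\le1$, and $c_a\ne0$ forces $|a-k|<2^{j(a)}<N|\xi_a|^6$. By independence,
$$
E\exp\Big(\lambda_0\sum_a|\xi_a|1_{N|\xi_a|^6>|a-k|}\Big)\le\prod_a\Big(1+Ce^{-\lambda_0(|a-k|/N)^{1/6}}\Big)\le e^{CN}.
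$$
Hence
\begin{equation}\label{heavy}
P\Big(\Big|\sum_IH_I\Lambda_I(k)\Big|>CN\Big)\le e^{-LN}.
\end{equation}

\emph{Step 4: the empirical covariances.} We claim that
\begin{equation}\label{Qsum}
P\Big(\mathcal A,\ \sum_jQ_{I_j}>CN\Big)\le e^{-LN}.
\end{equation}
If $2^j<N$, then $K_j<1$ and $Q_{I_j}\le C2^j$, so these levels contribute at most $CN$. By (\ref{bias}) it remains to bound $|T|^2$, where
$$
T=\big(2^{-j/2}(A_{I_j}-2^jC_j)\big)_{2^j\ge N}.
$$
This vector lies in a Euclidean space of dimension at most $2Nd^2$. So $|T|\le2\max_\theta\langle\theta,T\rangle$, where $\theta$ runs over a fixed set of at most $5^{2Nd^2}$ unit vectors. Fix such a $\theta=(\theta_j)$, and put $\theta_j=0$ when $2^j<N$ or $j=0$.

Condition on all the signs. The $\xi_a$ remain i.i.d. The pairs used at level $j$ now form a deterministic matching, in terms of the original indices, between $I_{j-1}$ and $I_j\setminus I_{j-1}$. Let $a'\in I_{j-1}$ be the partner of $a\in I_j\setminus I_{j-1}$. Then
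$$
A_{I_j}=\sum_{a\in I_j}\zeta_j(\xi_a)^{\otimes2}-\sum_{a\in I_j\setminus I_{j-1}}P_a,
\qquad P_a=\zeta_j(\xi_a)\otimes\zeta_j(\xi_{a'})+\zeta_j(\xi_{a'})\otimes\zeta_j(\xi_a).
$$
Reveal $\xi_k$ first, then the variables in $I_1\setminus I_0$, then those in $I_2\setminus I_1$, and so on. This writes $\langle\theta,T\rangle$ as a sum of martingale differences. For $a\in I_i\setminus I_{i-1}$ the difference is
$$
\sum_{j\ge i}2^{-j/2}\big\langle\theta_j,\zeta_j(\xi_a)^{\otimes2}-C_j\big\rangle-2^{-i/2}\langle\theta_i,P_a\rangle ,
$$
and for $a=k$ the last term is absent. Each difference is bounded by
$$
C\sum_{2^j\ge N}2^{-j/2}K_j^2\le CN^{-1/2}.
$$
The sum of the conditional variances is at most
$$
C\sum_i2^i\Big(\sum_{j\ge i}2^{-j/2}|\theta_j|\Big)^2+C\sum_i|\theta_i|^2\,2^{-i}\sum_{a\in I_{i-1}}|\zeta_i(\xi_a)|^2 .
$$
The first sum is bounded by Young's convolution inequality, and the second is bounded on $\mathcal A$.

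Freedman's inequality \cite{Fre} says that a martingale with increments bounded by $r$ exceeds $y$, while its predictable variance is at most $v$, with probability at most $\exp(-y^2/(2v+2ry))$. Thus
$$
P\big(\mathcal A,\ \langle\theta,T\rangle>y\sqrt N\big)\le e^{-cyN}\qquad(y\ge1).
$$
Taking $y$ large and summing over $\theta$ proves (\ref{Qsum}).

\emph{Step 5: proof of (c).} Let $F_j=|Y_{I_j}-Z_{I_j}|\,1_{I_j\text{ good}}$. Expand the exponential and use Lemma \ref{signs}. For a small $\lambda=\lambda(d,R)>0$ this gives
$$
E[e^{\lambda F_j}\mid\G_j]\le3e^{Q_{I_j}} .
$$
The variables $Q_{I_i}$ for $i\ge j$, and $F_i$ for $i>j$, are $\G_j$-measurable. Conditioning successively on $\G_1,\G_2,\dots$ yields
$$
E\exp\sum_j(\lambda F_j-Q_{I_j})\le3^J .
$$
Together with (\ref{Qsum}) and (\ref{heavy}), this shows that
$$
P\Big(\Big|\sum_Ie_I\Lambda_I(k)\Big|>CN\Big)\le4e^{-LN}.
$$
Take a union bound over $k\le2^N$. On the exceptional event use Cauchy--Schwarz, noting that by (b) the maximum over $k$ has $L^{2q}$ norm at most $CN2^N$. With $L$ large in terms of $q$, its $L^q$ norm is at most $CN$.

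The remaining part of $S_k-B_k$ is $k2^{-J}(S_{2^J}-\Gamma)$. Since $J=2N$, its maximum over $k\le2^N$ is bounded in $L^q$. QED

\section{Approximations to Brownian Rough Paths}\label{sec3}

On $[0,2^N]$ we interpolate between $S$ and $\bar B$ by the polygons
$$
W^0=S,\qquad W^j=W^{j-1}-E^j,\qquad E^j=\sum_{I\text{ of level }j}e_I\Lambda_I\qquad(1\le j\le N).
$$
Thus $W^j-\bar B$ is the linear interpolation of $S-B$ between multiples of $2^j$. We end the chain with $W^{N+1}=\bar B$, so that
$$
E^{N+1}_t:=W^N_t-W^{N+1}_t=t2^{-N}e_*,\qquad e_*=S_{2^N}-B_{2^N},\qquad\|e_*\|_q\le CN .
$$

Consider a block $I$ of level $j\le N$, and put $m=2^{j-1}$. For $a\in I^\mp$, the increments of $W^{j-1}$ and $W^j$ are, respectively,
\begin{equation}\label{incr}
\frac{\xi(I)\pm D_I}{2m}+\beta_a\qquad\text{and}\qquad\frac{\xi(I)\pm Z_I}{2m}+\beta_a .
\end{equation}
Here $(\beta_a)_{a\in I}$ is built from the $Z_{I'}$ with $I'\subsetneq I$. It is a standard Gaussian sequence conditioned to have sum zero on each half of $I$. By Theorem \ref{coupling}(a), it is independent of $(\xi(I),D_I,Z_I)$, and all these data are i.i.d.\ over the blocks of level $j$.

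\medskip
{\bf Proof of (\ref{rate1}).} We work on $[0,n]$ and rescale at the end.

\emph{First level.} Increments of $S-B$ over times $t-s\ge1$ are controlled by Theorem \ref{coupling}(c) and by the oscillations of $S$ and $B$ on unit intervals. For $t-s\le1$ use the H\"older norms of $S$ and $B$ on unit intervals. These norms have exponential moments, so their maximum over $n$ intervals is $O(N)$ in $L^q$. The $\alpha$-H\"older norm of $S-B$ is therefore $O(N)$ in $L^q$. Rescaling multiplies it by $n^{\alpha-1/2}$.

\emph{Second level.} Write $\mathbb S,\mathbb B$ for the second iterated integrals. We claim that for integers $s<t\le n$,
\begin{equation}\label{level2}
\|\mathbb S_{s,t}-\mathbb B_{s,t}\|_q\le CN^2\sqrt{t-s}.
\end{equation}
For the symmetric parts this follows from Theorem \ref{coupling}(c). The areas of $B$ and $\bar B$ differ by a sum of $t-s$ i.i.d.\ centred variables. It remains to compare the areas of $W^{j-1}$ and $W^j$.

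Put $V=(W^{j-1}+W^j)/2$ and $V_{s,t}=V_t-V_s$. Integration by parts shows that the difference of the areas over $[s,t]$ is
$$
\int_s^tE^j\wedge dV-\tfrac12(E^j_s+E^j_t)\wedge V_{s,t}.
$$
By Theorem \ref{coupling}(c), $\|V_{s,u}\|_{2q}\le CN\sqrt{t-s}$ for $s\le u\le t$.

Let $j\le N$. The boundary term is then at most $CN\kappa_j(2q)\sqrt{t-s}$ in $L^q$. Cut $[s,t]$ into complete blocks of level $j$ and at most two incomplete ones. The function $\Lambda_I$ has total variation one. Integrating by parts again, a piece of length $r$ contributes at most $CN\kappa_j(2q)\sqrt r$ in $L^q$.

The contributions of the complete blocks are i.i.d. They are also centred. Indeed, by (\ref{incr}) the contribution of $I$ is $e_I\wedge(\xi(I)/4+\ell(\beta))$ with $\ell$ linear. Here $\beta$ is centred and independent of $e_I$, and both $D_I$ and $Z_I$ are uncorrelated with $\xi(I)$. So the whole difference is at most $CN\kappa_j(2q)\sqrt{t-s}$ in $L^q$.

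For $j=N+1$ there is a single piece, and the same bound holds with $\|e_*\|_{2q}$ in place of $\kappa_j(2q)$. Summing over $j$ and using Theorem \ref{coupling}(b) gives (\ref{level2}).

Now let $\Theta$ be the largest of the following quantities:
\begin{itemize}
\item $(|\mathbb S_{s,t}-\mathbb B_{s,t}|+|S_{s,t}|+|B_{s,t}|)/\sqrt{t-s}$, for integers $s<t\le n$;
\item the $\alpha$-H\"older rough path norms of $\mathbf S$ and $\mathbf B$ on the unit intervals.
\end{itemize}
Then $\|\Theta\|_q\le CN^2n^{2/q}$. Since $2\alpha>1/2$, Chen's relation gives, for all real $s<t$ in $[0,n]$,
$$
|\mathbb S_{s,t}-\mathbb B_{s,t}|\le C(1+\Theta)^2(t-s)^{2\alpha}.
$$
After rescaling, the second level of $\rho$ has $L^{q/2}$ norm at most $CN^4n^{2\alpha-1+4/q}$. For large $q$ this is $O(n^{\alpha-1/2})$. QED

\section{The It\^o-map on a single block}\label{sec4}

Put $h=1/n$ and $f=(\sigma,b)$. Consider a block of length $M=2m\le2^N$, indexed from $0$, and let $\delta=Mh\le2$. Let $\beta$ be as in (\ref{incr}). For a deterministic $u=(u^-,u^+)\in\R^{2d}$, define
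$$
\Delta_k=(\sqrt h\,\beta_k+u^\pm/m,\ h),\qquad y_0=x,\qquad y_{k+1}=y_k+f(y_k)\Delta_k .
$$
The sign is that of the half containing $k$. We regard $y_k=y_k(x,u)$ as a function of $x$ and $u$.

Set $\omega=\sqrt\delta+|u|$. In this section $O(r)$ denotes a process whose maximum over $k\le M$ has $L^q$ norm at most $Ce^{C|u|}r$, for every $q$, uniformly in $x$, $M$ and $n$.

\begin{lemma}\label{block}
For $l=1,2,3$ and $\eta=(\eta^-,\eta^+)\in\R^{2d}$,
\begin{gather}
y_k-x=O(\omega),\qquad\partial_xy_k-\Id=O(\omega),\qquad\partial_u^ly_k=O(1),\label{b1}\\
\partial_uy_k\cdot\eta=\sigma(x)\sum_{i<k}\eta^\pm/m+O(\omega|\eta|),\label{b2}\\
\partial_xy_M=\Id+D\sigma(x)(u^-+u^+)+O(\omega^2).\label{b3}
\end{gather}
\end{lemma}

{\bf Proof.} We work in the filtration of $\beta$, and write $E_k$ for the conditional expectation given $\beta_0,\dots,\beta_{k-1}$. Suppose $r$ steps remain in the current half. Given the past, $\beta_k$ is Gaussian with covariance $(1-1/r)\Id$. Its conditional mean is a centred Gaussian vector with covariance at most $r^{-1}\Id$.

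Hence $\Delta_k=\mu_k+d_k$, where $\mu_k=E_k\Delta_k$ and $d_k$ is conditionally centred Gaussian with covariance at most $h\,\Id$. We have $|\mu_k|\ge h$ because of the time component, and
\begin{equation}\label{drift}
\sum_k\|\mu_k\|_q\le C\sqrt{q\delta}+2|u|,
\end{equation}
with $C$ independent of $q$. In particular $V_k=\sum_{i<k}|\mu_i|$ satisfies $Ee^{\lambda V_M}\le C_\lambda e^{2\lambda|u|}$ for every $\lambda>0$.

We use two estimates. First, for an adapted process $H$ and $q\ge2$, Burkholder's inequality and (\ref{drift}) give
\begin{equation}\label{int}
\Big\|\max_k\Big|\sum_{i<k}H_i\Delta_i\Big|\Big\|_q\le C\omega\,\max_i\|H_i\|_{2q}.
\end{equation}
Second, if $F$ is adapted and $L_k=F_k+\sum_{i<k}Df(y_i)L_i\Delta_i$, then
\begin{equation}\label{lin}
\max_k\|L_k\|_q\le Ce^{C|u|}\max_k\|F_k\|_{4q}.
\end{equation}
To prove this, put $G=L-F$ and $p=2q$. Taylor's formula, the centring of $d_k$ and the bound $h\le|\mu_k|$ give
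$$
E_k|G_{k+1}|^p\le|G_k|^p+(e^{C|\mu_k|}-1)(|G_k|^p+|F_k|^p).
$$
Multiply by the predictable factor $e^{-CV_{k+1}}$ and sum. Then
$$
E\big[e^{-CV_k}|G_k|^p\big]\le C\sum_iE\big[|\mu_i||F_i|^p\big]\le C(1+|u|)\max_i\|F_i\|_{2p}^p .
$$
Cauchy--Schwarz and the exponential moments of $V_M$ now yield (\ref{lin}).

The first bound in (\ref{b1}) is (\ref{int}). The derivative $\partial_xy$ solves the linear equation above with $F=\Id$. So the second bound follows from (\ref{lin}) and (\ref{int}).

The derivative $\partial_u^ly$ solves the same linear equation. Its forcing $F$ consists of sums $\sum H_i\Delta_i$ and $\sum H_i\,\partial_u\Delta_i$. Each $H_i$ is a product of a derivative of $f$ of order at most $l$ and derivatives of $y$ of order less than $l$. Since $\sum_i|\partial_u\Delta_i|\le C$, the third bound follows by induction on $l$.

Next,
$$
\partial_uy_k\cdot\eta=\sum_{i<k}\sigma(y_i)\eta^\pm/m+\sum_{i<k}Df(y_i)(\partial_uy_i\cdot\eta)\Delta_i .
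$$
This gives (\ref{b2}), by (\ref{b1}) and (\ref{int}). Finally, $Df(y_i)\partial_xy_i=Df(x)+O(\omega)$ and $\sum_{i<M}\Delta_i=(u^-+u^+,\delta)$. So (\ref{int}) gives (\ref{b3}). QED

\section{The optimal rate for the It\^o-map}\label{sec5}

We first record the standard way of accumulating local errors.

\begin{lemma}\label{global}
Let $q\ge2$, and let $(\Xi_l)_{0\le l\le2/\delta}$ be an adapted sequence with $\Xi_0=0$. Suppose that for some constant $\eta\ge0$,
\begin{align*}
|E_l(\Xi_{l+1}-\Xi_l)|&\le C\delta\,(|\Xi_l|+\eta),\\
(E_l|\Xi_{l+1}-\Xi_l|^q)^{1/q}&\le C\sqrt\delta\,(|\Xi_l|+\eta).
\end{align*}
Then $\|\max_l|\Xi_l|\|_q\le C'\eta$, with $C'$ independent of $\delta$.
\end{lemma}

{\bf Proof.} Let $g_l=\|\max_{i\le l}|\Xi_i|\|_q^2$. Apply Burkholder's inequality to the martingale part and Cauchy--Schwarz to the drift. This gives $g_l\le C\delta\sum_{i<l}(g_i+\eta^2)$. Gronwall's lemma concludes. QED

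\medskip
{\bf Proof of (\ref{rate2}).} We may take $q\ge8$. We may also take $n$ large in terms of the data, since both solutions have bounded moments. For $0\le j\le N+1$, let $(X^{[j]}_k)_{k\le2^N}$ be the scheme (\ref{Euler}) driven by the increments of $W^j$. Thus $X^{[0]}_k=X^n_{kh}$ for $k\le n$, and $X^{[N+1]}$ is the Gaussian Euler scheme for $X$.

\emph{Step 1: one block.} Fix $1\le j\le N$ and a block $I$ of level $j$. Write $\kappa=\kappa_j(2q)$, and set
$$
U=\tfrac{\sqrt h}2\big(\xi(I)+D_I,\ \xi(I)-D_I\big),\qquad U'=\tfrac{\sqrt h}2\big(\xi(I)+Z_I,\ \xi(I)-Z_I\big).
$$
By (\ref{incr}), the schemes $X^{[j-1]}$ and $X^{[j]}$ evolve across $I$ by the maps
$$
\Phi_k(x)=y_k(x,U),\qquad\Phi'_k(x)=y_k(x,U').
$$
The pair $(U,U')$ is independent of $\beta$. Both vectors have $L^p$ norms $O(\sqrt\delta)$ for every $p$. For each fixed $\lambda$, both $Ee^{\lambda|U|}$ and $Ee^{\lambda|U'|}$ are bounded once $n$ is large. We may therefore apply Lemma \ref{block} conditionally on $(U,U')$, at any point of the segment joining them.

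Since $EU=0$, (\ref{b1}) and (\ref{b3}) give, for deterministic $x,x'$,
\begin{align}
\big\|\max_k|\Phi_k(x)-\Phi_k(x')-(x-x')|\big\|_q&\le C\sqrt\delta\,|x-x'|,\label{s1}\\
\big|E[\Phi_M(x)-\Phi_M(x')]-(x-x')\big|&\le C\delta\,|x-x'|.\label{s2}
\end{align}

Next, $U-U'=\frac{\sqrt h}2(e_I,-e_I)$. For this choice of $\eta$, the sum in (\ref{b2}) equals $\sqrt h\,E^j_k$, with time counted from the start of $I$. Integrate (\ref{b2}) along the segment, and use (\ref{b1}) to replace $\sigma(x)$ by $\sigma(\Phi'_k(x))$. We obtain
\begin{equation}\label{s3}
\big\|\max_k|\Phi_k(x)-\Phi'_k(x)-\sqrt h\,\sigma(\Phi'_k(x))E^j_k|\big\|_q\le C\sqrt\delta\,\sqrt h\,\kappa .
\end{equation}
Note that $E^j$ vanishes at the end of the block.

At that time the mean error is smaller still:
\begin{equation}\label{s4}
\big|E[\Phi_M(x)-\Phi'_M(x)]\big|\le C\delta\,\sqrt h\,\kappa .
\end{equation}
To see this, let $\varphi(u)=Ey_M(x,u)$, and let $r$ be $\varphi$ minus its second order Taylor polynomial at $0$. By (\ref{b1}), $|Dr(u)|\le C|u|^2e^{C|u|}$. Since $Z_I$ is independent of $\xi(I)$, the vectors $U$ and $U'$ are both centred with covariance $mh\,\Id$. The Taylor polynomial thus has the same expectation under both. Hence
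$$
|E\varphi(U)-E\varphi(U')|=|Er(U)-Er(U')|\le C\delta\,\|U-U'\|_2,
$$
which gives (\ref{s4}).

\emph{Step 2: one level.} Let $\Xi_l=X^{[j-1]}_{lM}-X^{[j]}_{lM}$. The maps $(\Phi,\Phi')$ of successive blocks are i.i.d. Let $x$ and $x'$ be the values of the two schemes at the start of a block, and write
$$
\Phi_k(x)-\Phi'_k(x')=[\Phi_k(x)-\Phi_k(x')]+[\Phi_k(x')-\Phi'_k(x')].
$$
By (\ref{s1})--(\ref{s4}) at $k=M$, Lemma \ref{global} applies with $\eta=\sqrt h\,\kappa$. So $\|\max_l|\Xi_l|\|_q\le C\sqrt h\,\kappa$.

Now define
$$
R^j_k=X^{[j-1]}_k-X^{[j]}_k-\sqrt h\,\sigma(X^{[j]}_k)E^j_k .
$$
By (\ref{s1}) and (\ref{s3}), the maximum of $|R^j_k-\Xi_l|$ over the $l$th block has $L^q$ norm at most $C\sqrt\delta\,\sqrt h\,\kappa$. Sum the $q$th powers over the blocks, of which there are at most $2/\delta$. Since $q\ge2$, we get
\begin{equation}\label{onelevel}
\big\|\max_{k\le2^N}|R^j_k|\big\|_q\le C\sqrt h\,\kappa_j(2q).
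\end{equation}

\emph{Step 3: all levels.} Since $\sum_{j\le N}E^j=S-W^N$,
\begin{align*}
X^{[0]}-X^{[N]}={}&\sqrt h\,\sigma(X^{[N]})(S-W^N)+\sum_{j=1}^NR^j\\
&+\sqrt h\sum_{j=1}^N\big(\sigma(X^{[j]})-\sigma(X^{[N]})\big)E^j .
\end{align*}
We estimate the maxima over $k$. The first term is $O(N\sqrt h)$ in $L^q$ by Theorem \ref{coupling}(c). So is the second, by (\ref{onelevel}) and Theorem \ref{coupling}(b).

For the third term use the crude bound $\|\max_k|E^j_k|\|_q\le Cn^{1/q}\kappa_j(q)$. Together with (\ref{onelevel}), it gives
$$
\big\|\max_k|X^{[j]}_k-X^{[N]}_k|\big\|_q\le CN\sqrt h\,n^{1/q}.
$$
The third term is therefore at most $CN^2h\,n^{2/q}\le CN\sqrt h$ in $L^{q/2}$.

To compare $X^{[N]}$ with $X^{[N+1]}$, regard $[0,2^N)$ as one block. The two drivers share the same $\beta$. Their parameters $u$ are independent of $\beta$, have bounded exponential moments as in Step 1, and differ by $\frac{\sqrt h}2(e_*,e_*)$. The bound on $\partial_uy$ in (\ref{b1}) gives
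$$
\big\|\max_k|X^{[N]}_k-X^{[N+1]}_k|\big\|_q\le C\sqrt h\,\|e_*\|_{2q}\le CN\sqrt h .
$$

At the grid points, the Gaussian Euler scheme is within $C\sqrt h$ of $X$ in $L^q$. This is classical \cite{MT}, and also follows from Lemma \ref{global} with $\delta=h$. Between grid points, $X^n$ and $X$ oscillate by at most $\sqrt h$ times variables with uniformly bounded exponential moments. The maximum of these oscillations is $O(N\sqrt h)$ in $L^q$. As $q$ was arbitrary, (\ref{rate2}) follows. QED

\section{Applications and optimality}\label{sec6}

Estimate (\ref{rate2}) bounds the Wasserstein distance of any order between the laws of $X^n$ and $X$ on path space. In particular,
$$
|E\psi(X^n)-E\psi(X)|\le C\,\mathrm{Lip}(\psi)\,\frac{\log n}{\sqrt n}
$$
for every functional $\psi$ which is Lipschitz in the uniform norm. The same rate holds for the ordinary differential equation driven by the polygon $S^n$. This is a Wong--Zakai theorem for random walks, which we state in H\"older norm.

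\begin{corollary}
Let $\sigma\in C_b^4$ and $b\in C^3_b$. Let $z^n$ and $z$ solve
$$
dz^n=\sigma(z^n)\,dS^n+b(z^n)\,dt,\qquad dz=\sigma(z)\circ dB^n+b(z)\,dt
$$
from the same point. Under the coupling of Theorem \ref{main}, for all $0\le\gamma<1/2$ and $q<\infty$,
$$
\big\|\,|z^n-z|_{C^{0,\gamma}}\big\|_q\le C_\gamma\,n^{\gamma-1/2}\log n .
$$
\end{corollary}

{\bf Proof.} The process $z$ solves the It\^o equation with drift
$$
\tilde b=b+\tfrac12\sum_iD\sigma_i\,\sigma_i\in C^3_b .
$$
By Taylor's formula, one step of $z^n$ from $x$ equals
$$
x+\sqrt h\,\sigma(x)\xi_k+h\tilde b(x)+\tfrac h2\sum_{i,l}D\sigma_i(x)\sigma_l(x)\,(\xi_k^i\xi_k^l-\delta_{il})+O\big(h^{3/2}(1+|\xi_k|)^3\big).
$$
The double sum is centred. Apply Lemma \ref{global}, with $\delta=h$ and $\eta=\sqrt h$, to the difference between $z^n$ and the scheme (\ref{Euler}) with drift $\tilde b$. Together with (\ref{rate2}), this proves the claim at the grid points.

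On each step, the $\gamma$-H\"older norms of $z^n$ and $z$ are at most $h^{1/2-\gamma}$ times variables with uniformly bounded exponential moments. This gives the uniform bound, and the H\"older bound for $|t-s|\le h$. For $|t-s|\ge h$, divide the uniform bound by $h^\gamma$. QED

\medskip
The rates cannot be improved. The argument is the classical one going back to B\'artfai \cite{Ba}.

\begin{theorem}
Suppose $\xi$ is not Gaussian, and take $\sigma=\Id$, $b=0$. There is $c>0$ such that, for any sequence of couplings, with probability tending to one,
$$
\sup_{t\le1}|X^n_t-X_t|\ge c\,\frac{\log n}{\sqrt n},\qquad\rho(\mathbf S^n,\mathbf B^n)\ge c\,n^{\alpha-1/2}(\log n)^{1-\alpha}.
$$
If $P(|\xi|>x)\ge e^{-Cx}$ for large $x$, the exponent $1-\alpha$ can be replaced by $1$.
\end{theorem}

{\bf Proof.} Choose a unit vector $\theta$ such that $\theta\cdot\xi$ is not standard normal, and let $\mathcal I$ be its Cram\'er rate function. This function is analytic near $0$ and determines the law. So there is a small $x>0$ with $0<\mathcal I(x)\ne x^2/2$.

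Put $l=\lfloor\log n/\mathcal I(x)\rfloor$. By the Erd\H{o}s--R\'enyi law \cite{ER}, in probability,
$$
\max_{k\le n-l}\frac{\theta\cdot(S_{k+l}-S_k)}l\to x,\qquad
\max_{k\le n-l}\frac{\theta\cdot(B_{k+l}-B_k)}l\to\sqrt{2\mathcal I(x)}\ne x .
$$
These statements involve only the marginal laws. Under any coupling, therefore, $S-B$ has with high probability an increment of size at least $c\log n$ over some interval of length $l$. Rescaling gives both bounds.

Under the tail condition, some $|\xi_a|$ with $a<n$ exceeds $c\log n$ with high probability. All unit increments of $B$ on $[0,n]$ are $O(\sqrt{\log n})$ with high probability. This gives the last assertion. QED

\appendix

\section{Proof of Lemma \ref{signs}}

Let $g$ be a standard Gaussian vector independent of the signs. For $0<t<1$ put
$$
s=\sqrt{Mt},\qquad T_t=\sqrt{1-t}\,Y+sg,\qquad w_t(x)=E[\dot T_t\mid T_t=x].
$$
The field $w_t(x)$ is a linear combination of $x$ and $E[Y\mid T_t=x]$. As $Y$ takes finitely many values, $w$ is smooth and Lipschitz in $x$, locally uniformly in $t\in(0,1)$.

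The laws of $T_t$ solve the continuity equation for $w$, so they are transported by its flow. Let $\tilde T$ follow this flow, with $\tilde T_{1/2}$ distributed as $T_{1/2}$. Then $\tilde T_t$ has the law of $T_t$ for all $t$. Since $\int_0^1E|\dot T_t|\,dt<\infty$, the limits $\tilde T_0$ and $\tilde T_1$ exist almost surely. They have the laws of $Y$ and $Z$.

This is our coupling. It is measurable in $(v_i)$, it does not depend on $p$ or $R$, and
\begin{equation}\label{flow}
\|Y-Z\|_p\le\int_0^1\|w_t(T_t)\|_p\,dt .
\end{equation}

Let the $\eta_i$ be uniform on $[-1,1]$, independent of each other and of everything else. We have $E[\varepsilon_i\phi(\varepsilon_i)]=E\phi'(\eta_i)$ for smooth $\phi$. Put $a_i=\sqrt{1-t}\,(\eta_i-\varepsilon_i)v_i/s$. For a test function $\psi$,
\begin{align*}
E[\varepsilon_i\psi(T_t)]&=\sqrt{1-t}\;E[v_i\cdot\nabla\psi(T_t+sa_i)]\\
&=\frac{\sqrt{1-t}}s\,E\big[v_i\cdot(g+r(g,a_i))\,\psi(T_t)\big],
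\end{align*}
where
$$
r(g,a)=(g-a)e^{g\cdot a-|a|^2/2}-g .
$$
The second equality uses Gaussian integration by parts, followed by a shift of $g$.

Fix $p\ge2$ and let $\varrho_i=\max(1,|v_i|)$. Call the index $i$ \emph{small} at time $t$ if $\varrho_i\sqrt p\le s$, and \emph{large} otherwise. We have $2\dot T_t=-Y/\sqrt{1-t}+Mg/s$. Using the identity above for the small indices, we find that $2w_t(T_t)$ is the conditional expectation given $T_t$ of
\begin{equation}\label{vel}
-\frac1{\sqrt{1-t}}\sum_{\rm large}\varepsilon_iv_i+\frac1s\Big(M\,\Id-\sum_{\rm small}v_i\otimes v_i\Big)g-\frac1s\sum_{\rm small}(v_i\otimes v_i)\,r(g,a_i).
\end{equation}

For small $i$ we have $|a_i|\le2|v_i|/s\le2/\sqrt p$. By Taylor's formula,
$$
|r(g,a_i)-(g\otimes g-\Id)a_i|\le C|a_i|^2(1+|g|)^3e^{2|g|/\sqrt p}.
$$
The right side has $L^p$ norm at most $Cp^{3/2}|v_i|^2/s^2$. The $a_i$ are independent, centred, and independent of $g$. Hoeffding's inequality, applied given $g$, shows that
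$$
\Big\|\sum_{\rm small}(v_i\otimes v_i)(g\otimes g-\Id)a_i\Big\|_p\le C\,p^{3/2}s^{-1}(RM)^{1/2}.
$$
There are no small indices when $s<\sqrt p$. Thus (\ref{vel}) yields
\begin{align*}
\|w_t(T_t)\|_p\le C\Big[&\frac1{\sqrt{1-t}}\sum_{\rm large}|v_i|+\frac{\sqrt p}s\sum_{\rm large}|v_i|^2+\frac{p^{3/2}}{s^3}\sum_{\rm small}|v_i|^4\\
&+\frac{\sqrt p}s\,|A-M\,\Id|+\frac{p^{3/2}(RM)^{1/2}}{s^2}\,1_{s\ge\sqrt p}\Big].
\end{align*}

Now integrate, with $dt=2s\,ds/M$ and $0<s<\sqrt M$. The index $i$ is large exactly when $t<p\varrho_i^2/M$. Hence each of the first three terms contributes at most
$$
\frac{2p}M\sum_i\varrho_i^3\le2p(1+R).
$$
The fourth contributes $2\sqrt{pQ}\le p+Q$. The last contributes
$$
p\sqrt R\,(p/M)^{1/2}\log_+(M/p)\le Cp\sqrt R .
$$
By (\ref{flow}) the lemma holds for $p\ge2$, and hence for all $p\ge1$. QED

\begin{thebibliography}{KMT}

\bibitem[AJK]{AJK} A. Alfonsi, B. Jourdain, A. Kohatsu-Higa, Pathwise optimal transport bounds between a one-dimensional diffusion and its Euler scheme, Ann. Appl. Probab. 24 (2014).

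\bibitem[AKU]{AKU} S. Ankirchner, T. Kruse, M. Urusov, Wasserstein convergence rates for random bit approximations of continuous Markov processes, J. Math. Anal. Appl. 493 (2021).

\bibitem[Ba]{Ba} P. B\'artfai, Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation, Studia Sci. Math. Hungar. 1 (1966).

\bibitem[Bo]{Bo} T. Bonis, Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem, Probab. Theory Related Fields 178 (2020).

\bibitem[BFH]{BFH} E. Breuillard, P. Friz, M. Huesmann, From random walks to rough paths, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[Ch]{Ch} S. Chatterjee, A new approach to strong embeddings, Probab. Theory Related Fields 152 (2012).

\bibitem[CD]{CD} L. Coutin, L. Decreusefond, Stein's method for rough paths, Potential Anal. 53 (2020).

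\bibitem[Da]{Da} A. Davie, KMT theory applied to approximations of SDE, in: Stochastic Analysis and Applications 2014, Springer.

\bibitem[Ei]{Ei} U. Einmahl, Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case, J. Multivariate Anal. 28 (1989).

\bibitem[ER]{ER} P. Erd\H{o}s, A. R\'enyi, On a new law of large numbers, J. Analyse Math. 23 (1970).

\bibitem[FKo]{FKo} X. Fang, Y. Koike, From $p$-Wasserstein bounds to moderate deviations, Electron. J. Probab. 28 (2023).

\bibitem[FL]{FL} G. Flint, T. Lyons, Pathwise approximation of SDEs by coupling piecewise abelian rough paths, preprint (2015).

\bibitem[Fre]{Fre} D. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975).

\bibitem[F]{F} P. Friz, Continuity of the It\^o-map for H\"older rough paths with applications to the Support Theorem in H\"older norm, arXiv preprint (2003).

\bibitem[FK]{FK} P. Friz, Y. Kifer, Almost sure diffusion approximation in averaging via rough paths theory, Electron. J. Probab. 29 (2024).

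\bibitem[FR]{FR} P. Friz, S. Riedel, Convergence rates for the full Gaussian rough paths, Ann. Inst. Henri Poincar\'e Probab. Stat. 50 (2014).

\bibitem[KMT]{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, II, Z. Wahrsch. Verw. Gebiete 32 (1975) and 34 (1976).

\bibitem[LNP]{LNP} M. Ledoux, I. Nourdin, G. Peccati, Stein's method, logarithmic Sobolev and transport inequalities, Geom. Funct. Anal. 25 (2015).

\bibitem[L]{L} T. Lyons, Differential equations driven by rough signals, Rev. Mat. Iberoamericana 14 (1998).

\bibitem[MT]{MT} G. Milstein, M. Tretyakov, Stochastic Numerics for Mathematical Physics, Springer, 2004.

\bibitem[OV]{OV} F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, J. Funct. Anal. 173 (2000).

\bibitem[Za]{Za} A. Zaitsev, Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, ESAIM Probab. Stat. 2 (1998).

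\end{thebibliography}

\end{document}
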